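\documentclass[english,DIV=calc]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{babel,lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\newcommand{\T}{\mathbb{T}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title{N\'eel and Curie temperatures of quantum Heisenberg models in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the quantum XXZ model with spin $s$ and anisotropy $\Delta\in[-1,1]$ on the cubic lattice of large dimension $d$. For $\Delta\le0$, which includes the XY model and the Heisenberg antiferromagnet, we determine the $1/d$ correction to the mean-field critical temperature. For $s=\frac12$ this proves, in that range, a formula conjectured by Bj\"ornberg and Ueltschi. For $\Delta>0$ we prove that the formula bounds the critical temperature from above. Consequently, for every spin and all large $d$, the N\'eel temperature is strictly higher than the Curie temperature, as predicted by Rushbrooke and Wood.
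\end{abstract}

\section{Introduction}

\subsection{Research context}

On a bipartite lattice the classical Heisenberg ferromagnet and antiferromagnet are the same model, because one may reverse all spins of one sublattice. For quantum spins this reversal changes the commutation relations, and the two models are different. Mean-field theory still gives them the same critical temperature. From high-temperature series, Rushbrooke and Wood \cite{RW} predicted in 1963 that the N\'eel temperature exceeds the Curie temperature, by a relative amount of order $1/(zs(s+1))$ for coordination number $z$ and spin $s$. To our knowledge this inequality has not been proved on $\mathbb Z^d$ for any $d\ge3$.

The effect belongs to the first correction to mean-field theory. For the Ising model, the expansion of the critical point in powers of $1/d$ is due to Fisher and Gaunt \cite{FG}, and its first correction follows rigorously from the self-avoiding walk bound \cite{Fi} and the infrared bound \cite{FSS}. For percolation and self-avoiding walks one has the lace expansion \cite{HS}. See \cite{KS,BC} for other classical spin systems in high dimensions.

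Less is known for quantum spins. The infrared bound of Dyson, Lieb and Simon \cite{DLS} gives long-range order for the antiferromagnet and the XY model, but it does not identify the correction. The closest earlier work is that of Bj\"ornberg and Ueltschi \cite{BU}. Using the random loop representations of \cite{To,AN,Ue}, they computed the first two terms of the critical parameter on regular trees of large degree. They conjectured that their formula holds on $\mathbb Z^d$. For the spin-$\frac12$ XXZ model, normalized as in \eqref{eq:H} below, the conjecture reads
\begin{equation}\label{eq:BU}
 \frac{\beta_c}{2}=\frac1d+\frac1{d^2}\Big(1-\frac{(1-\Delta)(2+\Delta)}6\Big)+o(d^{-2}),
 \qquad -1\le\Delta\le1.
\end{equation}

Our approach combines two classical ideas. The first is Onsager's cavity argument \cite{On}, in which one removes a spin and expands in the field of its neighbours. The second is the quantum Lee--Yang theorem of Asano \cite{As} and Suzuki and Fisher \cite{SF}, which we use as a source of inequalities, following Newman \cite{Ne}. We need it for complex fields that depend on imaginary time and are not parallel. Related domains of fields for classical vector spins appear in \cite{LS,Liu,Sun}.

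We prove \eqref{eq:BU} for $\Delta\le0$ and extend it to every spin. For $0<\Delta\le1$ we prove only the inequality ``$\ge$''. The reverse inequality remains open there, because our proof of long-range order uses reflection positivity, which fails for the ferromagnet \cite{Sp}. The inequality we obtain is the one needed to compare the N\'eel and Curie temperatures. All our results require large $d$.

\subsection{Overview and organization of the paper}

To exclude long-range order it is not enough to expand local quantities up to a small power of $1/d$, since a weak magnetization could be hidden in the error. We need a self-consistency equation for the susceptibility whose error is a small \emph{multiple of the susceptibility}, however large that is. The Lee--Yang property gives estimates of this form. A correlation between an arbitrary spin and several local fields is bounded by its two-point function with one of the fields, times a small factor for each further field.

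We define the model in Sect.~\ref{sec:model} and state the main theorem in Sect.~\ref{sec:main}. The Lee--Yang bounds are proved in Sect.~\ref{sec:LY}. In Sect.~\ref{sec:eq} we derive the equation for the susceptibility, assuming that a certain short-range correlation is small. In Sect.~\ref{sec:end} we show that this assumption holds on one side of the predicted critical point and fails on the other.

\subsection{The model and long-range order}\label{sec:model}

Let $\T=(\mathbb Z/L\mathbb Z)^d$ with $L\ge6$ even, and let $z=2d$. We write $x\sim y$ for neighbours and $|x|$ for the graph distance to the origin. Each site carries spin operators $S_x^1,S_x^2,S_x^3$ of spin $s\in\{\frac12,1,\frac32,\dots\}$. For $\Lambda\subset\T$ and $\Delta\in[-1,1]$ the Hamiltonian is
\begin{equation}\label{eq:H}
 H_\Lambda=-\sum_{\{x,y\}\subset\Lambda,\ x\sim y}\ \sum_{a=1}^3\Delta_aS_x^aS_y^a,
 \qquad(\Delta_1,\Delta_2,\Delta_3)=(1,1,\Delta).
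\end{equation}
The case $\Delta=1$ is the ferromagnet and $\Delta=0$ is the XY model. For $\Delta=-1$, rotating one sublattice by $\pi$ about the third axis gives the antiferromagnet and turns $\sum_xS_x^1$ into the staggered magnetization. We set
\[
 \sigma^2=\tfrac13s(s+1),\qquad K=z\beta\sigma^2 .
\]
The mean-field critical point is $K=1$.

Let $Z_\Lambda=\tr e^{-\beta H_\Lambda}$. For $1\ge t_1\ge\dots\ge t_n\ge0$ define
\[
 \av{A_1(t_1)\cdots A_n(t_n)}_\Lambda
 =\frac1{Z_\Lambda}\tr\Big(e^{-(1-t_1)\beta H_\Lambda}A_1e^{-(t_1-t_2)\beta H_\Lambda}A_2\cdots A_ne^{-t_n\beta H_\Lambda}\Big).
\]
Factors given in another order are first sorted by time, and factors with equal times keep their order. We write $\bar A=\int_0^1A(t)\,dt$ and $M_\Lambda=\sum_{x\in\Lambda}\bar S_x^1$. Semicolons denote cumulants. Thus $\av{A_1(t_1);\dots;A_n(t_n)}$ is the mixed derivative of $\log\av{\prod_je^{\lambda_jA_j}(t_j)}$ at $\lambda=0$.

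These correlations are invariant under a common shift of the times modulo $1$, and under rotations of all spins by $\pi$ about a coordinate axis. In particular, single spins have mean zero, and two-point functions of different components vanish.

\begin{definition}
The Duhamel two-point function and the susceptibility are
\[
 B(x)=\av{\bar S^1_0\bar S^1_x}_\T,\qquad \chi=\sum_{x\in\T}B(x).
\]
The model has \emph{long-range order} if $\limsup_{L\to\infty}L^{-d}\chi>0$. We let $\beta_c(\Delta)$ be the infimum of all $\beta$ for which this holds.
\end{definition}

The Duhamel function of a self-adjoint operator with itself is at most its second moment \cite{DLS}. So this notion implies long-range order of the equal-time correlations.

All constants $C$, and all constants implied by $O(\cdot)$, depend only on $s$. In particular they are uniform in $d$, $L$, $\Delta$, $K\in[0,2]$ and all times.

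\section{The first correction to the critical temperature: main result}\label{sec:main}

The coefficient of the correction is
\begin{equation}\label{eq:kappa}
 \kappa(\Delta)=\frac{4+\Delta^2}5+\frac{8+5\Delta+2\Delta^2}{20\,s(s+1)},
\end{equation}
and we write $K_*=1+\kappa(\Delta)/z$.

\begin{theorem}\label{thm:main}
For every spin $s$ there are constants $A$ and $d_0$ such that the following holds for all $d\ge d_0$ and $\Delta\in[-1,1]$.
\begin{enumerate}
\renewcommand{\theenumi}{\Roman{enumi}}
\item If $0\le K\le K_*-Az^{-5/4}$, then for all even $L\ge6$,
\[
 \frac{\sigma^2}{2(K_*-K)}\le\chi\le\frac{2\sigma^2}{K_*-K}.
\]
The equal-time two-point functions are summable uniformly in $L$, and there is no spontaneous magnetization.
\item If $K_*+Az^{-5/4}\le K\le2$, then $\chi\ge z^2/A$ for all even $L\ge6$.
\item If $K_*+Az^{-5/4}\le K\le2$ and $\Delta\le0$, then
\[
 \liminf_{L\to\infty}L^{-d}\chi\ge\frac1{2z^2}.
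\]
\end{enumerate}
In particular, as $d\to\infty$,
\begin{equation}\label{eq:betac}
 \beta_c(\Delta)=\frac3{2d\,s(s+1)}\Big(1+\frac{\kappa(\Delta)}{2d}+O(d^{-5/4})\Big)
 \qquad\text{for }-1\le\Delta\le0,
\end{equation}
and \eqref{eq:betac} holds with ``$\ge$'' for $0<\Delta\le1$.
\end{theorem}

For $s=\frac12$ we have $\kappa(\Delta)=(4+\Delta+\Delta^2)/3$, and \eqref{eq:betac} gives \eqref{eq:BU}. For the two isotropic models,
\[
 \kappa(1)=1+\frac3{4s(s+1)},\qquad\kappa(-1)=1+\frac1{4s(s+1)}.
\]
This yields the following comparison.

\begin{corollary}
For every spin $s$, the N\'eel temperature $T_N=1/\beta_c(-1)$ and the Curie temperature $T_C=1/\beta_c(1)$ satisfy
\[
 T_N\ge\Big(1+\frac1{4d\,s(s+1)}-O(d^{-5/4})\Big)T_C.
\]
For all large $d$ there is an interval of temperatures in which the antiferromagnet has N\'eel order while the ferromagnet has bounded susceptibility.
\end{corollary}

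\section{Lee--Yang bounds for time-ordered correlations}\label{sec:LY}

In this section $\Lambda$ and $\beta$ are arbitrary, and we omit the index $\Lambda$.

\subsection{Elements from Lee--Yang theory}

Call an operator \emph{admissible} if it is a linear combination, with nonnegative coefficients, of the operators $S_x^1\pm iS_x^2$ and $S_x^1\pm iS_x^3$. For example, $S^1_x$ is admissible.

\begin{proposition}\label{prop:LY}
Let $P,E_1,\dots,E_n$ be admissible, let the times be arbitrary, and set
\[
 f(\lambda)=\Big\langle\prod_je^{\lambda E_j}(t_j)\Big\rangle,\qquad
 \varphi(\lambda)=\frac1{f(\lambda)}\Big\langle P(t)\prod_je^{\lambda E_j}(t_j)\Big\rangle .
\]
If $\re\lambda\ne0$, then $f(\lambda)\ne0$ and $\re\lambda\cdot\re\varphi(\lambda)\ge0$.
\end{proposition}

The argument is the contraction method of \cite{As,SF}. We give it in full because we need this particular form.

\begin{proof}
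Consider first $m$ spins $\frac12$, in the basis where
\[
 2S^1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
 2S^2=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
 2S^3=\begin{pmatrix}0&-i\\i&0\end{pmatrix}.
\]
Label product basis vectors by the set of spins with $S^1=-\frac12$. The \emph{symbol} of an operator $X$ is the polynomial $\sum_{I,J}X_{IJ}\prod_{i\in I}u_i\prod_{j\in J}w_j$. Let $\cL$ consist of $0$ and of the operators whose symbol has no zero in the open unit polydisc. It contains the identity. It is closed under tensor products and, by Hurwitz's theorem, under limits.

If $a+bu+cw+euw$ has no zero in the open bidisc, then $a\ne0$, and setting $u=w$ shows that $|e|\le|a|$. Hence $a+e\zeta\ne0$ for $|\zeta|<1$. Apply this contraction to each pair of inner variables in a product of two symbols and let $\zeta\to1$. It follows that $\cL$ is closed under products. Contracting $u_i$ with $w_i$ instead gives the trace. So if $X(\lambda)\in\cL\setminus\{0\}$ is holomorphic on a connected open set of parameters, then $\tr X(\lambda)$ has no zero or vanishes identically.

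Next we show that the operators we need belong to $\cL$. For $t\ge0$, the symbol of $\exp(t\sum_aS_1^aS_2^a)$ is a positive multiple of
\begin{equation}\label{eq:swap}
 (1+u_1w_1)(1+u_2w_2)+c\,(1+u_1w_2)(1+u_2w_1),\qquad c\ge0.
\end{equation}
After division by $(1+u_2w_1)(1+u_2w_2)$ this is $\psi(w_1)+c\psi(w_2)$, where $\psi(w)=(1+u_1w)/(1+u_2w)$. It does not vanish, since $\psi$ maps the disc onto a convex set that omits $0$. The symbol of $\exp(t(S^1_1S^1_2+S^2_1S^2_2-S^3_1S^3_2))$ has the form \eqref{eq:swap} with $u_2$ and $w_2$ exchanged. The vector $(1,1,\Delta)$ is a convex combination of $(1,1,\pm1)$, so the Lie product formula gives $e^{-tH}\in\cL$.

For one spin, each operator $P_0=S^1\pm iS^a$ with $a\in\{2,3\}$ has square zero. The symbol of $e^{\lambda P_0}=1+\lambda P_0$ is
\[
 1-u'w'+\frac\lambda2(1+u')(1+w')
 =\frac{(1+u')(1+w')}2\Big(\frac{1-u'}{1+u'}+\frac{1-w'}{1+w'}+\lambda\Big),
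\]
where $u',w'$ are $u,w$ multiplied by suitable fourth roots of unity. This has no zero for $\re\lambda>0$. The product formula then gives $e^{\lambda E}\in\cL$ for all admissible $E$.

For general $s$, write each spin as a sum of $2s$ spins $\frac12$, and insert in the trace the projection onto the tensors that are symmetric at every site. This projection is a limit of normalized ferromagnetic Heisenberg weights, so it lies in $\cL$. All other factors are invertible, so the products we consider are nonzero.

Since $f$ is entire and $f(0)=1$, we conclude that $f(\lambda)\ne0$ for $\re\lambda>0$. Now insert a further factor $1+\mu P_0$ at time $t$, where $P_0$ is as above and acts on one of the spins $\frac12$. The resulting function $f(\lambda)+\mu f_0(\lambda)$ has no zero with $\re\lambda>0$ and $\re\mu>0$. Therefore $\re(f_0/f)\ge0$. As $P$ is a nonnegative combination of such operators $P_0$, we obtain $\re\varphi\ge0$.

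Finally, the rotation by $\pi$ about the third axis preserves $H$ and maps the negative of an admissible operator to an admissible operator. This gives the case $\re\lambda<0$.
\end{proof}

\begin{lemma}\label{lem:pick}
In the setting of Proposition~\ref{prop:LY}, put $E=\sum_jE_j(t_j)$, and let $r\in(0,\infty]$ be the smallest modulus of a zero of $f$.
\begin{enumerate}
\item We have $\av{P(t)E}\ge0$. The cumulant with $k\ge1$ copies of $E$ satisfies
\[
 |\av{P(t);E;\dots;E}|\le k!\,\av{P(t)E}\,r^{-(k-1)}.
\]
\item We have $r^{-2}\le\av{E;E}$ and $r^{-4}\le|\av{E;E;E;E}|$.
\item If $W=\sum_yw(y)S^1_y$ with $w\ge0$, then
\[
 \frac{\tr(S_x^1e^{-\beta H+W})}{\tr e^{-\beta H+W}}\le\av{\bar S^1_x\bar W}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\zeta\mapsto i\varphi(-i\zeta)$ has nonnegative imaginary part in the upper half-plane. It is real analytic on $(-r,r)$ and vanishes at $0$. By the Nevanlinna representation \cite[Chapter~II]{Do},
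\begin{equation}\label{eq:nev}
 \varphi(\lambda)=\int\frac{\lambda}{1-i\xi\lambda}\,\nu(d\xi)
\end{equation}
for a finite positive measure $\nu$ on $[-1/r,1/r]$. Its total mass is $\varphi'(0)=\av{P(t)E}$, and the cumulant in (a) is $\varphi^{(k)}(0)$. This proves (a).

Summing over $P(t)=E_j(t_j)$ shows that $f'/f$ also has the form \eqref{eq:nev}. A zero of $f$ of modulus $r$ gives an atom at a point $\xi$ with $|\xi|=1/r$. Comparing residues shows that its mass is at least $r^{-2}$. Since $\av{E;E}=\nu(\mathbb R)$ and $\av{E;E;E;E}=-6\int\xi^2\,d\nu$, we get (b).

By \eqref{eq:nev}, $\re\varphi(1)\le\varphi'(0)$. Take $P=S_x^1$, $E_j=W/n$ and $t_j=j/n$, and let $n\to\infty$ to obtain (c).
\end{proof}

\subsection{Bounds on moments and cumulants}

Applying Lemma~\ref{lem:pick}(a) to $S_x^1+iS_x^a$ and $S_y^1\pm iS^a_y$ gives
\begin{equation}\label{eq:dom}
 |\av{S^a_x(t)S^a_y(t')}|\le\av{S^1_x(t)S^1_y(t')}\le G(x,y):=\sup_{u\in[0,1]}\av{S_x^1(u)S_y^1(0)}.
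\end{equation}
For nonnegative weights $w,w'$ on $\Lambda$ we write
\[
 S^a[w]=\sum_yw(y)S_y^a,\qquad G(w,w')=\sum_{x,y}w(x)w'(y)G(x,y).
\]

\begin{proposition}\label{prop:bounds}
Let $n\ge1$ and $A_j=S^{a_j}[w_j](t_j)$ for $0\le j\le n$, with $w_j\ge0$. Suppose that $G(w_0,w_j)\le\gamma$ and $G(w_i,w_j)\le\eta$ for $1\le i,j\le n$.
\begin{enumerate}
\item Both $|\av{A_0;A_1;\dots;A_n}|$ and $|\av{A_0A_1\cdots A_n}|$ are at most $n!\,C^n\gamma\,\eta^{(n-1)/2}$.
\item Let $n=3$. Suppose that all fourth cumulants of the operators $S^a[w_j]$ with $1\le a,j\le3$, at arbitrary times, have modulus at most $\theta$. Then $|\av{A_0;A_1;A_2;A_3}|\le C\gamma\sqrt\theta$.
\end{enumerate}
\end{proposition}

The variance of $A_0$ does not enter these bounds. This will allow us to take the total magnetization for $A_0$.

\begin{proof}
Each $A_j$ is a linear combination of two operators $E_j=(S^1[w_j]\pm iS^a[w_j])(t_j)$, where $a\in\{2,3\}$, with coefficients of modulus $\frac12$. So it suffices to bound $\av{E_0;\dots;E_n}$. Put $E_T=\sum_{j\in T}E_j$ for $T\subset\{1,\dots,n\}$. By polarization,
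\[
 n!\,\av{E_0;E_1;\dots;E_n}=\sum_T(-1)^{n-|T|}\av{E_0;E_T;\dots;E_T},
\]
with $n$ copies of $E_T$. By \eqref{eq:dom}, $\av{E_0E_T}\le2n\gamma$ and $\av{E_T;E_T}\le2n^2\eta$. Lemma~\ref{lem:pick} therefore gives
\[
 |\av{E_0;\dots;E_n}|\le2^n\cdot2n\gamma\,(2n^2\eta)^{(n-1)/2}.
\]
Since $n^n\le e^nn!$, this is the cumulant bound in (a). For (b), use the second inequality of Lemma~\ref{lem:pick}(b) instead, together with $|\av{E_T;E_T;E_T;E_T}|\le C\theta$.

The moment is a sum, over partitions of $\{0,\dots,n\}$ without singletons, of products of cumulants. A block of size $k$ contributes at most $(k-1)!\,C^k\gamma\eta^{(k-2)/2}$ if it contains $0$, and at most $(k-1)!\,C^k\eta^{k/2}$ otherwise. The products of the factors $(k-1)!$ sum to $(n+1)!$ over all partitions. This proves the moment bound.
\end{proof}

\section{The equation for the susceptibility}\label{sec:eq}

Let $D(x)=z^{-1}1_{|x|=1}$, and let $D^n$ be its $n$-th convolution power. We measure short-range order by
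\[
 \varrho=(D^8*B)(0).
\]

\begin{theorem}\label{thm:eq}
Let $d$ be large, $K\le2$ and $\varrho\le z^{-2}$. Then
\begin{equation}\label{eq:sc}
 \chi\Big(1-K+\frac{\kappa(\Delta)K^3}z\Big)=\sigma^2+O(\varepsilon),
 \qquad\text{where }\varepsilon=z^{-1}+\chi z^{-5/4}.
\end{equation}
\end{theorem}

To prove this, we remove a site $x$ and expand in its coupling to the field
\[
 h_x^a=\beta\sum_{y\in\Lambda,\ y\sim x}S_y^a .
\]
For $x\notin\Lambda$ we call the operators $h_x^a(t)$ the \emph{fields of $\Lambda$}. We shall see that they are close to static Gaussian variables of variance
\[
 v=z\beta^2\sigma^2=\frac{K^2}{z\sigma^2}.
\]
Their correlations with the magnetization obey Wick's rule to the accuracy we need (Lemma~\ref{lem:wick}), except for one term that comes from the commutation relations (Lemma~\ref{lem:three}). This term separates the antiferromagnet from the ferromagnet.

\subsection{A priori bounds on the two-point function}

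We write $G_\Lambda$ for the function in \eqref{eq:dom}.

\begin{lemma}\label{lem:apriori}
Let $K\le2$ and $|\T\setminus\Lambda|\le3$. Then $\sum_yG_\Lambda(x,y)\le C(1+\chi)$. If $\varrho\le z^{-2}$, then also
\begin{equation}\label{eq:G}
 G_\Lambda(x,y)\le Cz^{-\min(|x-y|,2)}.
\end{equation}
\end{lemma}

\begin{proof}
We work in the product eigenbasis of the $S^3_y$, where $S^1_y$ and $S_y^\pm=S^1_y\pm iS^2_y$ have nonnegative entries. Inequalities between matrices are meant entrywise. The exponential is monotone on real matrices with nonnegative off-diagonal entries. For any $\Lambda$ and $x\notin\Lambda$,
\[
 -\beta H_{\Lambda\cup\{x\}}=-\beta H_\Lambda+\tfrac12(S_x^+h_x^-+S_x^-h_x^+)+\Delta S^3_xh^3_x.
\]
The middle term has nonnegative entries, the last one is diagonal, and both have norm at most $C$. Hence $C^{-1}\le Z_{\Lambda\cup\{x\}}/Z_\Lambda\le C$. Dropping the middle term gives
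\begin{equation}\label{eq:remove}
 \av{S^1_y(t)S^1_{y'}(t')}_\Lambda\le C\av{S^1_y(t)S^1_{y'}(t')}_{\Lambda\cup\{x\}}.
\end{equation}
So it suffices to prove the lemma for the full torus.

Let $x\ne0$ and $\Lambda=\T\setminus\{x\}$. Let $Q$ be the rank-one projection at $x$ whose entries all equal $1/(2s+1)$. For a constant $c$ we have $S_x^1\le cQ$ and $\frac12(S_x^+h_x^-+S_x^-h_x^+)\le cQh^1_x$. Since $Q$ commutes with $-\beta H_\Lambda+cQh^1_x$,
\[
 G_\T(0,x)\le\frac C{Z_\Lambda}\tr\big(S^1_0e^{-\beta H_\Lambda+ch^1_x}\big).
\]
Lemma~\ref{lem:pick}(c), the bound $\|h_x^1\|\le C$ and \eqref{eq:remove} now give
\begin{equation}\label{eq:crude}
 0\le B(x)\le G_\T(0,x)\le C\,(D*B)(x)\qquad(x\ne0).
\end{equation}
Also $B(0)\le G_\T(0,0)\le s^2$, by H\"older's inequality for traces. Summing over $x$ proves the first claim.

Iterating $B\le s^2\delta_0+C\,D*B$ in \eqref{eq:crude} gives
\[
 G_\T(0,x)\le C\sum_{n=1}^7D^n(x)+C\,(D^8*B)(x)\qquad(x\ne0).
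\]
The function $D^8*B$ is positive definite, so the last term is at most $C\varrho$. A walk ending at $x$ must take at least $\min(|x|,2)$ steps along prescribed axes. Thus $D^n(x)\le Cz^{-\min(|x|,2)}$ for $n\le7$, and \eqref{eq:G} follows.
\end{proof}

For the rest of this section we assume the hypotheses of Theorem~\ref{thm:eq}. Let $|\T\setminus\Lambda|\le3$. Two distinct sites have at most two common neighbours. So \eqref{eq:G} gives
\begin{equation}\label{eq:off}
 \beta\sum_{y'\in\Lambda\setminus\{y\},\ y'\sim x}G_\Lambda(y,y')\le Cz^{-2}
 \qquad(x\notin\Lambda,\ y\in\Lambda).
\end{equation}
Let each of $A_1,\dots,A_n$ be a field of $\Lambda$ or an operator $z^{-1/2}S_y^a(t)$. By \eqref{eq:G} and \eqref{eq:off}, their weights satisfy $G_\Lambda(w_i,w_j)\le C/z$. By Lemma~\ref{lem:apriori} they also satisfy $G_\Lambda(1,w_j)\le C(1+\chi)$. Proposition~\ref{prop:bounds}(a) gives
\begin{equation}\label{eq:count}
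 \begin{aligned}
 |\av{A_1\cdots A_n}_\Lambda|&\le n!\,C^nz^{-n/2},\\
 |\av{M_\Lambda A_1\cdots A_n}_\Lambda|&\le n!\,C^n(1+\chi)\,z^{-(n-1)/2}.
 \end{aligned}
\end{equation}

\subsection{The cavity expansion}

Let $\tau$ be the normalized trace of time-ordered products of a single free spin. Rotation invariance and the commutation relations give, for factors in the written order,
\begin{equation}\label{eq:tau}
 \tau(S^a)=0,\qquad\tau(S^aS^b)=\sigma^2\delta_{ab},\qquad
 \tau(S^aS^bS^c)=\tfrac i2\sigma^2\epsilon_{abc}.
\end{equation}
For $y\notin\Lambda$, let $\av\cdot_0$ be the product of $\tau$ at $y$ and $\av\cdot_\Lambda$. For a product $X$ of operators at given times, the Dyson series reads
\begin{equation}\label{eq:dyson}
 \av X_{\Lambda\cup\{y\}}=\frac1R\sum_{n\ge0}\frac{\av{XV^n}_0}{n!},
 \qquad V=\sum_a\Delta_a\int_0^1S_y^a(t)h_y^a(t)\,dt,
\end{equation}
where $R=\sum_n\av{V^n}_0/n!$. We call this the \emph{expansion at $y$}, and $n$ the \emph{order} of a term.

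In our applications $X$ has a bounded number of factors. The factor $1/n!$ then cancels the factorial in \eqref{eq:count}, up to a polynomial in $n$. Hence, for large $d$, each tail of the series obeys the bound that \eqref{eq:count} gives for its first term. In particular $R=1+O(z^{-1})$. Moreover, if $X$ is a product of at most four spins at $y$ and $Y$ is a product of $k\le3$ fields of $\Lambda$, then
\begin{equation}\label{eq:fact}
 \av{XY}_{\Lambda\cup\{y\}}=\tau(X)\av Y_\Lambda+O(z^{-(k+1)/2}).
\end{equation}

\begin{lemma}\label{lem:wick}
Let $|\T\setminus\Lambda|\le2$.
\begin{enumerate}
\item For $y\in\Lambda$ we have $\av{M_\Lambda S^1_y(t)}_\Lambda=\chi+O((1+\chi)z^{-1/2})$.
\item For $x\notin\Lambda$ we have $\av{h_x^a(t)h_x^b(t')}_\Lambda=v\delta_{ab}+O(z^{-3/2})$. For adjacent $x,y\notin\Lambda$ we have $\av{h_x^a(t)h_y^b(t')}_\Lambda=O(z^{-2})$.
\item Any three fields $A_1,A_2,A_3$ of $\Lambda$ satisfy $\av{M_\Lambda;A_1;A_2;A_3}_\Lambda=O(\varepsilon)$.
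\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $\Lambda=\T$ the left side equals $\chi$. For $x\notin\Lambda$, expand $\av{(M_\Lambda+\bar S^1_x)S_y^1(t)}_{\Lambda\cup\{x\}}$ at $x$. In the part with $M_\Lambda$, order zero is $\av{M_\Lambda S^1_y(t)}_\Lambda$ and order one vanishes. By \eqref{eq:count}, the higher orders sum to $O((1+\chi)z^{-1/2})$. In the part with $\bar S_x^1$, order zero vanishes and the rest is $O(z^{-1/2})$. Applying this at most twice proves (a).

(b) By \eqref{eq:dom} and \eqref{eq:off}, pairs of distinct sites contribute $O(z^{-2})$ to either correlation. In the first one, each of the $z+O(1)$ diagonal terms equals $\beta^2(\sigma^2\delta_{ab}+O(z^{-1/2}))$ by \eqref{eq:fact}. In the second one there are no diagonal terms, since the torus is bipartite.

(c) By Proposition~\ref{prop:bounds}(b) with $\gamma=C(1+\chi)$, it suffices to show that any four fields satisfy
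\begin{equation}\label{eq:k4}
 \av{A_1;A_2;A_3;A_4}_\Lambda=O(z^{-5/2}).
\end{equation}
The field $A_1$ is $\beta$ times a sum of at most $z$ spins. So it is enough to prove \eqref{eq:k4} with $A_1$ replaced by one spin at a site $y\in\Lambda$. We suppress components and times, and split the other fields as
\[
 A_j=\beta c_jS_y+A_j',\qquad c_j\in\{0,1\},
\]
where $A'_j$ is the corresponding field of $\Lambda\setminus\{y\}$.

The term $\av{S_y;A_2';A_3';A_4'}_\Lambda$ is $O(z^{-3})$. This follows from Proposition~\ref{prop:bounds}(a) with $\eta=C/z$ and, by \eqref{eq:off}, $\gamma=Cz^{-2}$. The terms with exactly two spins at $y$ have the form $\beta\av{S_y;S_y;A_i';A_j'}_\Lambda$. By \eqref{eq:fact},
\[
 \av{S_yS_yA_i'A_j'}_\Lambda-\av{S_yS_y}_\Lambda\av{A'_iA'_j}_\Lambda=O(z^{-3/2}),
 \qquad\av{S_yA'_i}_\Lambda=O(z^{-1}),
\]
so these terms are $O(z^{-5/2})$. The terms with three or four spins at $y$ are $O(\beta^2z^{-1/2})$ and $O(\beta^3)$, again by \eqref{eq:fact}. This proves \eqref{eq:k4}.
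\end{proof}

\subsection{The three-point term}

\begin{lemma}\label{lem:three}
For $\Lambda=\T\setminus\{x\}$,
\[
 \av{M_\Lambda h^a_x(t)h_x^b(t')}_\Lambda
 =z^2\beta^3\chi\;\tau\big(\bar S^1S^a(t)S^b(t')\big)+O(\varepsilon).
\]
\end{lemma}

\begin{proof}
Fix $y\sim x$ and put $\Lambda'=\Lambda\setminus\{y\}$. Let $k_x$ and $k_y$ be the fields of $\Lambda'$ at $x$ and $y$. Then $h_x=\beta S_y+k_x$ and $M_\Lambda=M_{\Lambda'}+\bar S_y^1$. Since $z\beta\le C$, the lemma follows by summing over $y$ once we show
\begin{align}
 \av{M_\Lambda S_y^a(t)S_y^b(t')}_\Lambda
 &=z\beta\chi\;\tau\big(\bar S^1S^a(t)S^b(t')\big)+O(1+\chi z^{-1/2}),\label{eq:diag}\\
 \av{M_\Lambda S_y^a(t)k_x^b(t')}_\Lambda&=O(\varepsilon).\label{eq:nondiag}
\end{align}
By \eqref{eq:fact}, the summand $\bar S^1_y$ of $M_\Lambda$ contributes $O(1)$ to \eqref{eq:diag} and $O(z^{-1})$ to \eqref{eq:nondiag}. For the summand $M_{\Lambda'}$ we use the expansion at $y$.

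In \eqref{eq:diag}, order zero vanishes. Order one is $\tau(\bar S^1S^a(t)S^b(t'))\av{M_{\Lambda'}\bar k^1_y}_{\Lambda'}$, and Lemma~\ref{lem:wick}(a) shows that the second factor is $z\beta\chi+O((1+\chi)z^{-1/2})$. The higher orders sum to $O((1+\chi)z^{-1/2})$.

In \eqref{eq:nondiag}, order zero vanishes as well. By invariance under time shifts, order one is $\sigma^2\Delta_a\av{M_{\Lambda'}\bar k^a_y\bar k^b_x}_{\Lambda'}$. This is proportional to a third derivative at $\lambda=0$ of
\[
 \tr\exp\Big(-\beta H_{\Lambda'}+\lambda_1\sum_{y'\in\Lambda'}S^1_{y'}+\lambda_2k^a_y+\lambda_3k^b_x\Big).
\]
Time reversal preserves $H_{\Lambda'}$ and changes the sign of every spin. So this trace is even in $\lambda\in\mathbb R^3$, and order one vanishes.

Order two is a sum of integrals of
\[
 \tau\big(S^a(t)S^c(u)S^{c'}(u')\big)\,
 \av{M_{\Lambda'}k_y^c(u)k_y^{c'}(u')k^b_x(t')}_{\Lambda'}.
\]
By \eqref{eq:tau} only $c\ne c'$ contributes, and then the pairing of the two fields $k_y$ vanishes. The other two pairings are $O((1+\chi)z^{-2})$ by Lemma~\ref{lem:wick}(b). The fourth cumulant is $O(\varepsilon)$ by Lemma~\ref{lem:wick}(c). Finally, the higher orders sum to $O((1+\chi)z^{-3/2})$ by \eqref{eq:count}.
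\end{proof}

\subsection{Computation of the coefficient}

\begin{proof}[Proof of Theorem~\ref{thm:eq}]
We need two more single-spin quantities. By \eqref{eq:tau}, $\tau(\bar S^1S^a(t)S^b(t'))$ equals $\pm\frac i2\sigma^2(1-2|t-t'|)$ if $\{a,b\}=\{2,3\}$, and it vanishes otherwise. Hence
\begin{equation}\label{eq:t3}
 \frac12\sum_{a,b}\Delta_a\Delta_b\int_0^1\!\!\int_0^1\tau\big(\bar S^1S^a(t)S^b(t')\big)^2\,dt\,dt'=-\frac{\Delta\sigma^4}{12}.
\end{equation}
Next, $\tau(\bar S^1\bar S^1\bar S^a\bar S^a)$ is a fourth derivative of the radial function $\tau(e^{\lambda\cdot S})$. It therefore equals $q(1+2\delta_{a1})$, where
\[
 q=\tfrac13\tau\big((S^1)^4\big)=\frac{\sigma^2(9\sigma^2-1)}{15}.
\]
Note that $\sum_a\Delta_a^2(1+2\delta_{a1})=4+\Delta^2$.

Let $\Lambda=\T\setminus\{x\}$, $h=h_x$ and $\mu=\av{M_\Lambda\bar h^1}_\Lambda$. By Lemma~\ref{lem:wick}(a), $\mu=z\beta\chi+O((1+\chi)z^{-1/2})$. Lemmas~\ref{lem:three} and \ref{lem:wick} give, at all times,
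\begin{align}
 \av{M_\Lambda h^a(t)h^b(t')}_\Lambda&=\frac{\mu v}{\sigma^2}\,\tau\big(\bar S^1S^a(t)S^b(t')\big)+O(\varepsilon),\label{eq:Mhh}\\
 \av{M_\Lambda h^ah^bh^c}_\Lambda&=\mu v\,(\delta_{a1}\delta_{bc}+\delta_{b1}\delta_{ac}+\delta_{c1}\delta_{ab})+O(\varepsilon).\label{eq:Mhhh}
\end{align}

We first expand $\chi=\av{(\bar S_x^1+M_\Lambda)\bar S^1_x}_\T$ at $x$. The summand $\bar S_x^1$ contributes $\sigma^2+O(z^{-1})$. For the summand $M_\Lambda$, order zero vanishes and order one is $\sigma^2\mu$. Order two is given by \eqref{eq:t3} and \eqref{eq:Mhh}, and order three by \eqref{eq:Mhhh}. The higher orders sum to $O(\varepsilon)$. Thus
\begin{equation}\label{eq:first}
 R\chi=\sigma^2+\sigma^2\mu-\frac{\Delta\sigma^2}{12}\,\mu v+\frac{4+\Delta^2}2\,q\,\mu v+O(\varepsilon).
\end{equation}

By translation invariance, $z\beta\chi=\av{(\bar S^1_x+M_\Lambda)\bar h^1}_\T$. We expand this at $x$ too. The summand $\bar S^1_x$ contributes $O(z^{-1})$. For the summand $M_\Lambda$, order zero is $\mu$, order one vanishes, and order two is given by \eqref{eq:Mhhh}. The higher orders sum to $O(\varepsilon)$. Thus
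\begin{equation}\label{eq:second}
 Rz\beta\chi=\mu+\frac{4+\Delta^2}2\,\sigma^2\mu v+O(\varepsilon).
\end{equation}

Solve \eqref{eq:second} for $\mu$, insert the result in \eqref{eq:first}, and divide by $R$. Since $v=O(z^{-1})$ and $R=1+O(z^{-1})$, we find
\[
 \chi=\sigma^2+K\chi\bigg[1-v\Big(\frac\Delta{12}+\frac{4+\Delta^2}2\Big(\sigma^2-\frac q{\sigma^2}\Big)\Big)\bigg]+O(\varepsilon).
\]
Here $\sigma^2-q/\sigma^2=(6\sigma^2+1)/15$ and $v=K^2/(z\sigma^2)$. So the square bracket equals $1-\kappa(\Delta)K^2/z$, with $\kappa$ as in \eqref{eq:kappa}. This is \eqref{eq:sc}.
\end{proof}

\section{The two sides of the transition}\label{sec:end}

We now prove Theorem~\ref{thm:main}. The function $1-K+\kappa(\Delta) K^3/z$ is $O(z^{-2})$ at $K=K_*$, and its derivative on $[0,2]$ is $-1+O(z^{-1})$. So whenever $\varrho\le z^{-2}$, Theorem~\ref{thm:eq} gives
\[
 \chi\Big((K_*-K)\big(1+O(z^{-1})\big)+O(z^{-5/4})\Big)=\sigma^2+O(z^{-1}).
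\]
Choose $A$, and then $d_0$, large enough. For $K\le2$ with $|K-K_*|\ge Az^{-5/4}$ we obtain
\begin{equation}\label{eq:imp}
 \varrho\le z^{-2}\quad\Longrightarrow\quad\tfrac12\sigma^2\le(K_*-K)\chi\le2\sigma^2.
\end{equation}

A closed walk cannot use a coordinate axis exactly once. Hence $D^8(0)\le Cz^{-4}$ and $D^{16}(0)\le Cz^{-8}$, both on $\T$ and on $\mathbb Z^d$. Since $D^8$ is maximal at $0$ and $B\ge0$,
\begin{equation}\label{eq:rho}
 \varrho\le Cz^{-4}\chi.
\end{equation}

\subsection{Bounded susceptibility}

\begin{proof}[Proof of Theorem~\ref{thm:main}(I)]
Fix $L$ and consider $K\in[0,K_*-Az^{-5/4}]$. At $K=0$ we have $\chi=\sigma^2$, so $\varrho\le\frac12z^{-2}$ by \eqref{eq:rho}. If $\varrho\le z^{-2}$ at some point of the interval, then \eqref{eq:imp} gives $\chi\le Cz^{5/4}$ there. By \eqref{eq:rho} this improves the bound to $\varrho\le Cz^{-11/4}\le\frac12z^{-2}$. As $\varrho$ is continuous in $K$, we have $\varrho\le z^{-2}$ on the whole interval. Now \eqref{eq:imp} gives the bounds on $\chi$.

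Summability follows from Lemma~\ref{lem:apriori} and \eqref{eq:dom}. If we add $-\lambda\sum_xS^1_x$ to $H_\T$ with $\lambda>0$, then the magnetization per site is at most $\beta\lambda\chi$, by Lemma~\ref{lem:pick}(c). This tends to $0$ as $\lambda\downarrow0$, uniformly in $L$.
\end{proof}

\subsection{Long-range order}

\begin{proof}[Proof of Theorem~\ref{thm:main}(II) and (III)]
Let $K_*+Az^{-5/4}\le K\le2$. The conclusion of \eqref{eq:imp} is impossible because $\chi\ge0$. Hence $\varrho>z^{-2}$ for every $L$, and (II) follows from \eqref{eq:rho}.

For $\Delta\le0$ the model is reflection positive. The infrared bound of Dyson, Lieb and Simon \cite{DLS} (see \cite{BU2} for general anisotropy) states that $\hat B(p)=\sum_xe^{ip\cdot x}B(x)$ satisfies
\[
 \hat B(p)\le\frac1{z\beta\,(1-\hat D(p))}\qquad(p\ne0),
 \qquad\text{where }\hat D(p)=\frac1d\sum_{j=1}^d\cos p_j .
\]
Insert this in $\varrho=L^{-d}\sum_p\hat D(p)^8\hat B(p)$ and let $L\to\infty$. By the Cauchy--Schwarz inequality,
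\[
 z^{-2}\le\liminf_{L\to\infty}L^{-d}\chi
 +C\Big(\int\hat D^{16}\Big)^{1/2}\Big(\int(1-\hat D)^{-2}\Big)^{1/2},
\]
with normalized integrals over $[-\pi,\pi]^d$. The first integral equals $D^{16}(0)\le Cz^{-8}$. For the second, note that $1-\hat D$ is the average of its five-dimensional versions over all choices of five coordinates. By Jensen's inequality, the integral is at most its value for $d=5$, which is finite. So the last term is $O(z^{-4})$, and (III) follows.
\end{proof}

\end{document}
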